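# The critical dimension for finding stationary points

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the $p$th derivative of a function is Lipschitz, regularization methods find an $\epsilon$-stationary point with $O(\epsilon^{-(p+1)/p})$ queries. The known matching lower bounds for general algorithms need a dimension that grows as $\epsilon\to0$. We determine exactly the fixed dimensions in which this exponent is optimal for randomized algorithms: they are $d\ge 3+3/p$. Thus the exponent $2$ of gradient descent is optimal precisely for $d\ge6$, and the exponent $3/2$ of regularized Newton methods precisely for $d\ge5$. In every smaller dimension we give an algorithm that uses polynomially fewer queries.

## 1. Introduction

Fix integers $p,d\ge1$ and write $q=p+1$ and $m=d-1$. Let $f:\mathbb R^d\to\mathbb R$ have an $\mathcal L$-Lipschitz $p$th derivative and satisfy $f(0)-\inf f\le\Delta$. A query at $x$ returns $f(x),\nabla f(x),\dots,\nabla^pf(x)$. The task is to find $x$ with $\|\nabla f(x)\|\le\epsilon$. By rescaling, its difficulty depends only on
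$$T=\Delta\,\mathcal L^{1/p}\epsilon^{-(p+1)/p}.$$
Let $\mathsf Q_{p,d}(T)$ be the least number of queries with which a randomized algorithm succeeds with probability at least $2/3$ on every such $f$.

### Previous results

Gradient descent ($p=1$), cubic regularization [12] ($p=2$) and higher-order regularization [3] give $\mathsf Q_{p,d}(T)=O(T)$. Curtis, Robinson and Samadi [8] proved the $O(\epsilon^{-3/2})$ bound for a broad framework of inexact regularized Newton methods. The optimality result they invoke concerns a restricted class of methods; see [6].

For general algorithms, Carmon, Duchi, Hinder and Sidford [5] proved an $\Omega(T)$ lower bound in dimension polynomial in $T$. For $p=2$, a recent result of Wu et al. [14] implies this bound for $d\ge C\log T$. They leave fixed dimension open.

The fixed-dimensional problem goes back to Vavasis [13] and Bubeck and Mikulincer [4], who worked on a cube. On $\mathbb R^d$, Hollender and Zampetakis [9] gave an $O(\epsilon^{-(d-1)})$ algorithm for $p=1$, and Zhou, Sugiyama and Suzuki [15] extended it to all $p$. This beats $O(T)$ only for $d\le2$. To my knowledge, the best lower bound in any fixed dimension was the two-dimensional bound $\Omega(1/\epsilon)$ of [9, 11], stated there for deterministic algorithms. (If function values are withheld, deterministic algorithms need $\Omega(\epsilon^{-2})$ gradients already for $d=1$ [7].) Hollender and Zampetakis pose fixed $d\ge3$, and higher-order methods, as their two open problems.

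### New results

**Theorem 1.** If $d>3+3/p$, then $\mathsf Q_{p,d}(T)=\Theta(T)$. If $4\le d\le3+3/p$, then $\mathsf Q_{p,d}(T)\ge T^{pd/(3q)-o(1)}$, which is $\epsilon^{-d/3+o(1)}$ for $\Delta=\mathcal L=1$. The lower bounds hold even for $C^\infty$ functions and queries that return derivatives of all orders.

**Theorem 2.** If $d<3+3/p$, there is $c=c(p,d)>0$ such that $\mathsf Q_{p,d}(T)=O(T^{1-c})$.

Together these give
$$\boxed{\ \mathsf Q_{p,d}(T)=T^{1-o(1)}\quad\Longleftrightarrow\quad d\ge3+3/p.\ }$$

| Order | Classical rate | Polynomially improvable | Exponent optimal |
|---|---|---|---|
| $p=1$ | $\epsilon^{-2}$ | $d\le5$ | $d\ge6$ |
| $p=2$ | $\epsilon^{-3/2}$ | $d\le4$ | $d\ge5$ |
| $p\ge3$ | $\epsilon^{-(p+1)/p}$ | $d\le3$ | $d\ge4$ |

In the last column the rate is optimal up to a constant factor, except possibly for $(p,d)=(1,6)$ and $(3,4)$.

The proof of Theorem 2 gives no numerical value of $c$. A simpler argument gives an explicit bound in dimension three.

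**Proposition 3.** For $p=1$ and $d=3$, $O(T^{6/7})$ queries suffice. For $\Delta=\mathcal L=1$ this is $O(\epsilon^{-12/7})$.

We count queries only, not arithmetic. The exact exponents for $3\le d<3+3/p$ remain open, as does the threshold for deterministic algorithms.

Hiding a random path, and sampling before descending, are ideas from Aldous's work on local search [1]. The tree search in Section 3 is in the spirit of [2], and the passage to uniform subsets is a standard pigeonhole argument; see [10]. The proofs below are self-contained, and notation introduced within a section is local to it.

## 2. The lower bound

**Proposition 4.** Let $d\ge4$, and let the real number $\kappa$ satisfy $\kappa\ge q$ and $\kappa>d/(d-3)$. There are $c,C>0$ such that for every large $n$ there is a random $C^\infty$ function $f$ on $\mathbb R^d$ with the following properties.

1. Always, $f(0)-\inf f\le Cn$ and $\|\nabla^\nu f\|\le Cn^{1-\nu/\kappa}$ for $1\le\nu\le q$.
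2. An algorithm making $Q\ge1$ queries, each returning all derivatives, outputs a point with $\|\nabla f\|\le c$ with probability at most $C\sqrt{Q/n}$.

*Proof of Theorem 1 from Proposition 4.* Consider $c^{-1}\lambda f(x/\lambda)$ with accuracy $\epsilon=1$. For a suitable $\lambda\asymp n^{(1-q/\kappa)/p}$, its $p$th derivative is $1$-Lipschitz and its initial gap is $O(n^{(q/p)(1-1/\kappa)})$. It requires $\Omega(n)$ queries. If $d>3+3/p$, then $q>d/(d-3)$ and we take $\kappa=q$. Otherwise let $\kappa\downarrow d/(d-3)$, so that $1-1/\kappa\to3/d$. ∎

For $\kappa=q$, the function $n^{-1}f(n^{1/q}x)$ has all derivatives of orders $1,\dots,q$ bounded independently of $n$. So the lower bound also holds under the additional smoothness assumptions of [8].

Write points as $(s,y)\in\mathbb R\times\mathbb R^m$ and call $s$ *time*. The function will descend at unit rate along a random path $y=\gamma(s)$. Smoothness forces a deep valley to be wide, and a wide valley can be followed with long steps. To prevent this, we repeatedly widen the valley into a *room* whose floor conceals a smaller copy of the construction. The path leaves the room through a side wall, at a random place and time.

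### 2.1 Scales

Choose $1<\sigma'<\sigma\le3/2$ with $\sigma$ close to $1$, and then a large constant $\ell_0$. Define
$$\ell_{j+1}=\ell_j^{\frac{m-\sigma}{m-2\sigma}},\qquad e_j=\ell_j^{-\sigma},\qquad A_j=\ell_j^{m-\sigma},\qquad W_j=\ell_j^{1-2\sigma/d},$$
and define $D_j,E_j$ by $D_j^m=E_j^{m-1}W_j=A_j$. Then
$$\frac{A_j}{\ell_j^m}=\frac{A_{j-1}}{A_j}=\frac{W_j^m}{E_j^{m-1}\ell_j}=e_j. \tag{1}$$
Moreover,
$$\ell_{j+1}^{\sigma/\kappa}\ll W_j\ll D_j\ll E_j\ll\ell_j,\qquad \ell_{j-1}\ll D_j, \tag{2}$$
where $\ll$ means smaller by a fixed positive power of $\ell_j$. To verify (2), compare exponents at $\sigma=1$. The first relation is then exactly $\kappa>d/(d-3)$.

Set $L_0=6\ell_0$, $n_0=1$, $b_0=0$ and
$$b_j=\lceil\ell_j^{\sigma'}/L_{j-1}\rceil,\qquad L_j=b_jL_{j-1}+6\ell_j,\qquad n_j=b_jn_{j-1}.$$
Then $n_j\le L_j\le2\ell_j^{\sigma'}$. Since $\sum_j\ell_j^{1-\sigma'}<\infty$, we also have $L_j\lesssim n_j$. With $\delta=\sigma/\sigma'-1\in(0,\frac12)$,
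$$e_j\lesssim n_j^{-1-\delta}. \tag{3}$$
Implied constants in this section never depend on $j$ or $n$.

Fix a smooth $\vartheta$ that equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and has positive derivative in between. Put $\varphi(z)=\vartheta(2-|z|)$ and $\phi(y)=\prod_{k=1}^m\varphi(y_k)$.

### 2.2 The path and the rooms

A *block* $B$ of level $j$ occupies a half-open time interval of length $L_j$. We drop the subscript $j$ while describing it. The block has independent uniform random variables
$$U\in[-\ell,\ell]^m,\qquad\zeta\in[-\tfrac14,\tfrac14]^m,\qquad u\in[0,\ell].$$
Its path runs from a *center* $a$ to an endpoint $a'$ with $\|a'-a\|_\infty\le\ell$. Both points are supplied by its parent. Its room is
$$R_B(s,y)=\omega(s)\prod_{k=1}^m\varphi\Big(\frac{y_k-a_k}{r_k(s)}\Big).$$
There are five phases. In each, $t$ is the time since the phase began and $\theta=\vartheta(t/\ell)$. In phases 1–3, $\omega=1$.

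1. **Open** (duration $\ell$). Put $\gamma=a$ and $r_k=\frac14(4D)^\theta$.

2. **Children** (duration $b_jL_{j-1}$; absent if $j=0$). Keep $r_k=D$ and run $b_j$ blocks of level $j-1$ in succession. The $g$th child runs from $a^{g-1}$ to
$$a^g=a+\operatorname{fold}(U_1+\dots+U_g).$$
Here $a^0=a$, the variable $U_g$ belongs to the $g$th child, and $\operatorname{fold}$ reflects each coordinate repeatedly into $[-D/4,D/4]$.

3. **Flatten** (duration $\ell$). Put $r_k=D^{1-\theta}E^\theta$ for $k<m$ and $r_m=D^{1-\theta}W^\theta$, so that $\prod_kr_k=A$. Put
$$\gamma_k=a_k+r_k\big[(1-\theta)(a^{b_j}_k-a_k)/D+\theta\zeta_k\big].$$

4. **Exit** (duration $3\ell$). Keep the $r_k$ and $\gamma_1,\dots,\gamma_{m-1}$ fixed. Put
$$\omega=1-\vartheta(t/\ell-2),\qquad\gamma_m'=\omega\cdot\vartheta\big(4(t-u)/W\big).$$

5. **Travel** (duration $\ell$). Put $R_B=0$ and $\gamma=(1-\theta)a''+\theta a'$, where $a''$ is the point at which phase 4 ended.

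Given $n$, choose $J$ with $n_{J-1}<n\le n_J$. The *root* is a special block of level $J$, with center $0$ and no room. It performs only phase 2, with $\lceil n/n_{J-1}\rceil$ children, during an interval $[0,L)$ with $L\asymp n$. We regard the root as lasting forever, and keep $\gamma$ constant before $0$ and after $L$. Blocks of level $0$ are *leaves*. There are at least $n$ of them.

The path is smooth. By (2) and induction, the following hold in the maximum norm.

* During a non-root block of level $j$, the support of its room and the $W_j$-neighborhood of the path stay within $5\ell_j$ of its center.
* During its phase 2, the path and all descendants' rooms stay within $D_j/2$ of its center.

In particular, the path and all rooms stay within $L$ of the origin. Since $E\log\ell\le\ell$, in phases 1, 3, 4 and 5 we have, for $1\le\nu\le q$,
$$\|\gamma^{(\nu)}\|\lesssim W^{1-\nu},\qquad|r_k^{(\nu)}|\lesssim r_k^{1-\nu},\qquad|\omega^{(\nu)}|\lesssim\ell^{-\nu}. \tag{4}$$

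### 2.3 The function

Let $\rho$ and $\tilde\rho$ equal $1$ on $(-\infty,4]$, and for $z\ge4$ let
$$\rho'(z)=\tfrac12z^{1/\kappa-1}\vartheta(z-4)\big(1-\vartheta(z/L-1)\big),\qquad\tilde\rho'(z)=\tfrac12\vartheta(z-4).$$
Thus $\rho(z)\asymp\min\{z,L\}^{1/\kappa}$ and $\tilde\rho(z)\asymp z$ for $z\ge4$. Also $0\le\rho'\le\frac12$ and $|\rho^{(\nu)}|\lesssim\rho^{1-\nu}$, and likewise for $\tilde\rho$.

For each integer $i$ we define a *layer* $\Phi_i$, born at time $i$. Its age is $s-i$.

* For $i>L$, put $\Phi_i=0$.
* For $i<-6L$, put $\Phi_i=\phi(y/\tilde\rho(s-i))$. These *outer* layers equal $1$ when $s\ge0$ and $\|y\|_\infty\le2L$.
* The other layers are *ordinary*, and all count as born in the root. Layer $i$ has radius $\rho_i=\rho(s-i)$ and *tube* $\tau_i=\phi((y-\gamma(s))/\rho_i)$. At time $s$ it is *attached* to the largest non-root block $B$ that contains $s$ and starts after time $i$. Put
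$$\Phi_i=1-(1-\tau_i)(1-R_B),$$
or $\Phi_i=\tau_i$ if there is no such block.

During its first four time units a room has $r_k\le\frac12$, so it is supported where $\tau_i=1$. Hence every $\Phi_i$ is smooth, and every layer with $i\le L$ and age at most $4$ equals $\phi(y-\gamma(s))$.

By (2), while a block of level $j+1$ lasts, all layers born in it have
$$\rho_i\le W_j/8. \tag{5}$$
This applies to every layer attached to a block $B$ of level $j$, since such a layer was born in the parent of $B$.

Say that $B$ is *sheltering* during phases 2 and 3, and during the part $t<u+W/4$ of phase 4. At these times $|\gamma_k-a_k|\le r_k/2$ and $r_k\ge W$. By (5), an attached tube is then supported where $R_B=1$. Therefore
$$\Phi_i=R_B\quad\text{for every layer attached to a sheltering block }B. \tag{6}$$
We call such layers *sheltered*.

Let $\chi(z)=\int_{z-1}^z\vartheta$. It increases from $0$ to $1$ on $[0,2]$, and $\sum_i\chi'(s-i)=1$. Define
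$$f(s,y)=-s+2\sum_{i\in\mathbb Z}\chi(s-i)\big(1-\Phi_i(s,y)\big).$$
The sum is locally finite, and $f(0)=0$. Keeping only the terms $i>L$ shows that $f\ge-L-3$.

In the next two proofs we may assume, by continuity, that $s$ is not an endpoint of a phase.

**Lemma 5.** For $1\le\nu\le q$, $\|\nabla^\nu f\|\lesssim n^{1-\nu/\kappa}$.

*Proof.* Fix $(s,y)$. Layers of age at most $2$ contribute $O(1)$. An outer layer that is nonconstant near this point has radius comparable to $\|y\|_\infty\ge1$. There are $O(\|y\|_\infty)$ such layers, and each contributes $O(\|y\|_\infty^{-\nu})$.

Among the ordinary layers already born, $O(\min\{r^\kappa,n\})$ have radius at most $2r$, and
$$\min\{r^\kappa,n\}\,r^{-\nu}\le n^{1-\nu/\kappa}. \tag{7}$$

First consider unsheltered layers whose tubes are nonconstant near the point. They have $r/2\le\rho_i\le r$, where $r=\|y-\gamma(s)\|_\infty$. If $0<s<L$, let $B$ be the smallest block containing $s$. All its non-root ancestors are sheltering, so these layers were born in the parent of $B$. By (4) and (5), their tubes have $\nu$th derivatives $O(r^{-\nu})$. The same holds for other $s$, where $\gamma$ is constant.

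The room of such a layer either has all $r_k\ge\rho_i/2$, or is in phase 1 and supported where $\tau_i=1$. So each of these layers contributes $O(r^{-\nu})$, and (7) bounds the total.

Every remaining layer is locally constant or locally equal to its room. Since the rooms are nested, at most one room is nonconstant near the point. Let $r=\min_kr_k$ for that room. As just observed, the layers locally equal to it have $\rho_i\le2r$. Each contributes $O(r^{-\nu})$, and (7) applies again. ∎

**Lemma 6.** There is $c>0$ such that $\|\nabla f\|>c$ outside the set
$$\Sigma=\{(s,y):s>L,\ \|y-\gamma(L)\|_\infty<2\}.$$

*Proof.* Use (6) for sheltered layers. Each layer is then a nondecreasing function of $\omega$ and of one-dimensional *factors* $\xi=\varphi((y_k-z(s))/r(s))$. The speeds $z',r'$ are bounded, so $|\partial_s\xi|\lesssim|\partial_k\xi|$. Let $\Xi_k$ be the collection of factors in coordinate $k$. The chain rule gives
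$$\partial_kf=-\sum_{\xi\in\Xi_k}c_\xi\partial_k\xi,\qquad\partial_sf=1-2\beta+\eta-\sum_k\sum_{\xi\in\Xi_k}c_\xi\partial_s\xi.$$
Here $c_\xi\ge0$, the term $\eta\ge0$ comes from $\omega'\le0$, and $\beta=\sum_i\chi'(s-i)\Phi_i$. We have $0\le\beta\le\phi(y-\gamma(s))$, with equality on the right for $s\le L$.

If a factor equals $1$ at $\gamma_k(s)$, then $\partial_k\xi$ is zero or has the sign of $\gamma_k-y_k$. If this sign property holds for all $\xi\in\Xi_k$ with $c_\xi>0$, there is no cancellation in $\partial_kf$. Consequently
$$\sum_{\xi\in\Xi_k}c_\xi|\partial_s\xi|\lesssim|\partial_kf|. \tag{8}$$

The sign property can fail only for the $m$th factor of a room in phase 4, at a point with
$$a_m+W<y_m<a_m+2W,\qquad y_m\le\gamma_m.$$
We claim that in this exceptional case $\partial_s\xi\le0$ for every $\xi\in\Xi_m$. The room factors do not move, and the outer factors are locally constant. If a tube factor has nonzero derivative, then $0<\gamma_m-y_m\le W/4$ by (5). Hence $a_m+W<\gamma_m<a_m+3W$, and in this range $\gamma_m'=1$. Therefore
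$$\partial_s\xi=-\Big(1+\rho_i'\,\frac{y_m-\gamma_m}{\rho_i}\Big)\partial_m\xi\le0,$$
because $\partial_m\xi\ge0$, $\rho_i'\le\frac12$ and $|y_m-\gamma_m|\le2\rho_i$. This proves the claim.

In all cases, then, $\partial_sf\ge1-2\beta-C\|\nabla_yf\|$. This proves the lemma when $\|y-\gamma(s)\|_\infty\ge2$, since there $\beta=0$.

Now suppose $s\le L$ and $\|y-\gamma(s)\|_\infty<2$. A layer attached to a block in phase 4 has age at least $\ell_0$. Its radius is therefore at least $2$, and its tube equals $1$ at our point. Hence $\eta=0$, and the exceptional factor has coefficient zero. So there is no cancellation in any coordinate, and
$$|\partial_sf-(1-2\beta)|\le C\|\nabla_yf\|,\qquad\|\nabla_yf\|\ge2\|\nabla\phi(y-\gamma(s))\|.$$
The second inequality keeps only a layer of age between $2$ and $3$. If $\beta\notin[\frac14,\frac34]$, the first inequality bounds $\|\nabla f\|$ below. Otherwise the second does, because $\nabla\phi\ne0$ on the compact set $\{\frac14\le\phi\le\frac34\}$. ∎

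### 2.4 The future is hidden

Let $s_v$ be the starting time of the $v$th leaf, and let $I(s)$ be the number of leaves started by time $s$. Let $\mathcal F_v$ be generated by the random variables of all blocks that have ended by time $s_v$. It determines $f$ on $\{s<s_v\}$ and the rooms of all blocks containing leaf $v$.

**Lemma 7.** For each $v$ there are an $\mathcal F_v$-measurable oracle $O_v$ and a random set $H_v$, with $\Sigma\subset H_v\subset\{s\ge s_v\}$, such that $O_v$ agrees with the true oracle outside $H_v$. For each $(s,y)$ with $s\ge s_v$,
$$\Pr\big[(s,y)\in H_v\mid\mathcal F_v\big]\lesssim(1+I(s)-v)^{-1-\delta}.$$

*Proof.* Fix $s\ge s_v$. Let $B$, of level $j$, be the smallest block containing both leaf $v$ and time $s$. Write $\Gamma(r)=\gamma(s)+[-r,r]^m$. If $j=0$, let the slice of $H_v$ at time $s$ be all of $\mathbb R^m$; the bound is then trivial. For $j\ge1$, define the slice to be

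* **(a)** $\Gamma(W_{j-1})\cup\operatorname{supp}R_{B'}(s,\cdot)$, if $s$ lies in a child $B'$ of $B$;
* **(b)** $\Gamma(W_{j-1})$, if $s$ lies after the children and $B$ is sheltering or is the root;
* **(c)** $\Gamma(W_j)$ otherwise.

Outside this slice, the ordinary layers born in $B$ vanish to infinite order, by (5) and the nesting of rooms. By (5) and (6), the older ordinary layers agree to infinite order with rooms determined by $\mathcal F_v$. All other layers are deterministic. Making these substitutions in the formula for $f$ defines $O_v$.

We need two density estimates.

*The folded walk.* A sum of $g\ge1$ independent uniform variables on $[-\ell,\ell]$ has a unimodal density bounded by $C/(\ell\sqrt g)$. Folding sums this density over two arithmetic progressions of difference $D$, which gives at most $C/(\ell\sqrt g)+C/D$. So after $g$ further steps, the walk in phase 2 of a level-$j$ block has conditional density at most
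$$\pi_g=C\big(g^{-m/2}\ell_{j-1}^{-m}+A_j^{-1}\big).$$

*The exit.* Consider a fixed time in phase 4 or 5 of a non-root level-$j$ block. Condition on everything before its phase 3. Then
$$\Pr[\text{the block is not sheltering and }y\in\Gamma(W_j)]\lesssim e_j. \tag{9}$$
Indeed, once $t\ge u+W_j/4$ in phase 4, $\gamma_m$ equals $W_j\zeta_m-u$ plus a known quantity. On this event $\gamma$ has density $O(1/(E_j^{m-1}\ell_j))$. In phase 5, $\gamma$ is a convex combination of two independent points that both obey this density bound. One coefficient is at least $\frac12$, so $\gamma$ obeys it too. Now (1) gives (9).

Return to $B$. Let $g\ge1$ be the number of walk steps from the center of the child containing leaf $v$ to the center of $B'$ in case (a), or to the end of the walk otherwise. Then
$$1+I(s)-v\le\min\{2gn_{j-1},\,n_j\}. \tag{10}$$

In case (a), during phases 1–4 of $B'$, the slice is the translate by the center of $B'$ of an independent set of volume $O(A_{j-1})$. So it contains $y$ with probability $O(A_{j-1}\pi_g)$. During phase 5, the center must lie within $5\ell_{j-1}$ of $y$. Applying (9) to $B'$ gives probability $O(\ell_{j-1}^m\pi_ge_{j-1})=O(A_{j-1}\pi_g)$.

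In case (b), $\gamma(s)$ has density $O(\pi_g)$. For the root, and for phase 3 with $\theta\le\frac12$, this follows from the density of the walk's endpoint and from $\prod_kr_k=D_j^m$. At the other times, $\zeta$ gives density $O(1/A_j)$. Since $W_{j-1}^m\le A_{j-1}$, the probability is again $O(A_{j-1}\pi_g)$.

Case (c) is covered by (9). By (1), the total probability is $O(e_{j-1}g^{-m/2}+e_j)$. Since $m/2\ge1+\delta$, (3) and (10) finish the proof. ∎

*Proof of Proposition 4.* Only part 2 remains. Fix the algorithm's random seed, and count its output as one of its $Q$ queries. By Lemma 6, a successful run queries a point of every $H_v$.

For each $v\le n$, simulate the algorithm with the oracle $O_v$, continuing arbitrarily if the answers become inconsistent. The simulated queries are $\mathcal F_v$-measurable. They agree with the true queries up to and including the first one in $H_v$.

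Say that a query has *class $h$ for $v$* if $2^h\le1+I(s)-v<2^{h+1}$. Put $M_h=2^{h(1+\delta/2)}\sqrt{Q/n}$. On a successful run, for each $v$ there is $h\ge0$ such that one of the following holds.

* The true run has more than $M_h$ queries of class $h$ for $v$. For a given $h$ this happens for at most $2^hQ/M_h$ values of $v$.
* One of the first $\lfloor M_h\rfloor$ simulated queries of class $h$ lies in $H_v$. By Lemma 7 this has probability $O(M_h2^{-h(1+\delta)})$.

Summing over $v$ and $h$ gives
$$n\Pr[\text{success}]\lesssim\sum_{h\ge0}\Big(\frac{2^hQ}{M_h}+nM_h2^{-h(1+\delta)}\Big)\lesssim\sqrt{Qn}.\qquad∎$$

## 3. The algorithm

By adding dummy variables, it suffices to prove Theorem 2 for
$$d=3\ \text{(any $q$)},\qquad(q,d)=(2,5),\qquad(q,d)=(3,4). \tag{11}$$

The algorithm runs a classical method and occasionally launches a search for a much lower point. A point from which all searches fail must be surrounded by large sublevel sets. We show that, in the cases (11), these volume requirements cannot be met along a long run.

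### 3.1 Basic steps and tests

Rescale so that $\mathcal L=1$, $\epsilon=2q+1$ and $f(0)-\inf f\le T$. This changes $T$ by a constant factor. The degree-$p$ Taylor polynomial $P_x$ satisfies
$$|f(z)-P_x(z)|\le\|z-x\|^q,\qquad\|\nabla f(z)-\nabla P_x(z)\|\le\|z-x\|^p.$$

The *basic step* $x^+$ minimizes $P_x(z)+2\|z-x\|^q$ over $\|z-x\|\le1$, with a fixed rule for ties. If $\|x^+-x\|<1$, then $\|\nabla f(x^+)\|\le2q+1$. We then say that the step *terminates*, and the whole algorithm stops with this solution. Otherwise,
$$\|x^+-x\|=1,\qquad f(x^+)\le f(x)-1,\qquad f(x^+)\le f(z)+3\ \text{ whenever }\|z-x\|\le1. \tag{12}$$
Iterating the step gives the *basic trajectory* from $x$.

Write $z\preceq x$ if $f(z)+\frac12\|z-x\|\le f(x)$. This relation is transitive. A *chain* is a sequence of points with nonterminating basic steps such that
$$x_{i+1}\preceq x_i,\qquad f(x_{i+1})\le f(x_i^+).$$
Basic trajectories, before termination, are chains, and so are subsequences of chains. By (12), $\|x_i-x_j\|\le1$ implies $|i-j|\le4$. Hence a chain has $O(1)$ points in each unit cube.

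For $w\ge1$ define the thickened sublevel set
$$S(h,w)=\{f\le h+w^q\}+B(0,w),$$
where balls are closed. It increases with $h$ and $w$.

Let $z_w(y)$ minimize $P_y$ on $B(y,w)$. The *$(h,w)$-test* queries $y$ and accepts if $P_y(z_w(y))\le h+2w^q$. It accepts every point of $S(h,w)$. Whenever it accepts,
$$f(z_w(y))\le h+3w^q\qquad\text{and so}\qquad B(y,w)\subset S(h,2w). \tag{13}$$

### 3.2 Searches

Fix an integer $k\ge7$, and put $\Lambda=T^{1/k}$ and $K=\lceil\sqrt T\rceil$. A *search from $x$*, with $h=f(x)$, has a budget $\lambda\ge1$ and a width $w\ge1$. It begins with one of two explorations, which is cut off after $\lambda$ queries.

**Flood exploration.** Run breadth-first search from $x$ on the points of the lattice $x+(w/\sqrt d)\mathbb Z^d$ in $B(x,4\Lambda^3\lambda)$. Apply the $(h,w)$-test to each point reached, and continue from each accepted point to its $3^d-1$ neighbors.

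**Tree exploration.** The further parameters are a width $W'$, a depth $J\le k$, side lengths $r_0\ge\dots\ge r_J$, sample sizes $n_i$, probabilities $\theta_i$ and an intensity $\nu$. For a cube $Q$, write $3Q$ and $5Q$ for its concentric dilates.

1. The dyadic $r_0$-cube $Q_0$ containing $x$, and its neighbors, are *live* at level $0$.
2. For $i=1,\dots,J$, consider each dyadic $r_i$-subcube $Q$ of a live cube of level $i-1$. Apply the $(h,W')$-test to $n_i$ uniform points of $3Q$. If any is accepted, make $Q$ live with probability $\theta_i$.
3. For each live cube $Q$ of level $J$, query the points of a Poisson process of intensity $\nu$ on $3Q$.

All random choices are independent. By (13) and a union bound, for $i\ge1$,
$$\mathbb E[\text{number of live cubes of level }i]\le\theta_1\cdots\theta_i\,\frac{n_i}{r_i^d}\operatorname{vol}\big(S(h,2W')\cap5Q_0\big). \tag{14}$$

**Finishing a search.** Query $z_w(y)$ for every explored point $y$. Among these points with $f(z)\le h-\Lambda^3\lambda$, if there are any, choose one minimizing $f(z)+\frac12\|z-x\|$. Take $\lambda$ basic steps from it. The search *succeeds* if a step terminates or the final point is $\preceq x$. A search costs $O(\lambda)$ queries.

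A search succeeds whenever it explores a point of $S(f(x'),w)\cap B(x',\varrho)$, where
$$x'\preceq x,\qquad f(x')\le h-2\Lambda^3\lambda,\qquad\varrho+7w^q\le\lambda. \tag{15}$$
Indeed, by (13) the corresponding $z$ has $f(z)\le h-\Lambda^3\lambda$ and $f(z)+\frac12\|z-x\|\le h+\lambda/2$. Each basic step lowers the latter expression by at least $\frac12$.

We use all searches whose parameters, other than $J$, are powers of two in $[1/K,K]$. Their number is $(\log T)^{O(k)}$, which is at most $\Lambda$ for large $T$.

### 3.3 The main loop

Start at $0$. At the current point $x$, do the following.

1. Compute $x^+$.
2. With probability $1/K$, follow the basic trajectory for $K$ steps, only to see whether it terminates.
3. Run each search from $x$ independently with probability $1/\lambda$, where $\lambda$ is its budget.
4. Move to the lowest point among $x^+$ and the results of the successful searches.

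An iteration costs $O(\Lambda)$ queries in expectation, and the iterates before the last form a chain.

Call $x$ *stuck* if its basic trajectory does not terminate within $K$ steps and every search from $x$ succeeds with probability less than $1/\Lambda$.

**Proposition 8.** In each case of (11) there is $k\ge7$ such that, for all large $T$ and all $f$, every chain of stuck points in $\{f\le f(0)\}$ has at most $T/\Lambda^2$ elements.

*Proof of Theorem 2 from Proposition 8.* At an iterate whose trajectory terminates within $K$ steps, the run ends with probability at least $1/K$. The expected number of such iterates is at most $K$.

Consider the potential $f(x)-\inf f+\Lambda^3K$, set to zero when the run ends. It starts below $2T$ and never increases. At any other iterate that is not stuck, some search is run and succeeds with probability at least $1/(\lambda\Lambda)$. So the potential falls by at least $\Lambda^2$ in expectation. The expected number of these iterates is at most $2T/\Lambda^2$.

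With Proposition 8, the expected cost is $O(\Lambda(K+T/\Lambda^2))=O(T^{1-1/k})$. Markov's inequality finishes the proof. ∎

### 3.4 The volume exponent

Suppose Proposition 8 is false. For each $k$ choose a counterexample $(T,f,X)$, where $X$ is a chain of more than $T/\Lambda^2$ stuck points. Take $T$ so large that $\Lambda\to\infty$ as $k\to\infty$.

Put $N=T^{1/\sqrt k}$. Then $\Lambda=N^{o(1)}$, while $K$ eventually exceeds every fixed power of $N$. From now on, all objects are sequences indexed by $k$. Write $A\lessapprox B$ for $A\le N^{o(1)}B$, and $A\approx B$ if this holds in both directions. A *scale* is a sequence $\approx N^c$ for some fixed $c>0$.

A nonempty $Y\subset X$ is an *$r$-thread* if it meets $\lessapprox|Y|/s$ dyadic cubes of side $s$, uniformly for dyadic $1\le s\le r$. The set $X$ is an $r$-thread for every scale $r$. Indeed, its values lie in an interval of length $T$, and $\|x-x'\|\le2|f(x)-f(x')|$ on $X$.

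Define
$$\mathcal V(Y,W,r)=\operatorname{vol}\Big(S\big(\max_Yf,W\big)\cap\big(Y+B(0,r)\big)\Big).$$
For $t>0$, let $\alpha(t)$ be the infimum of
$$\liminf_{k\to\infty}\ \log_W\frac{\mathcal V(Y,W,r)}{|Y|}$$
over all scales $W$, all $r\approx W^t$ and all $r$-threads $Y$. Thus
$$\mathcal V(Y,W,r)\gtrapprox|Y|\,W^{\alpha(t)}. \tag{16}$$
This bound is uniform over a family of threads with a common $N^{o(1)}$ factor, as one sees by applying it to the worst member for each $k$.

Counting unit cubes gives $\alpha\ge0$, and counting $r$-cubes gives $\alpha(t)\le mt$. Since $\mathcal V$ increases with $r$, the function $\alpha$ is nondecreasing. Since $\mathcal V$ increases with $W$, the function $\alpha(t)/t$ is nonincreasing. Hence $\alpha$ is continuous.

**Lemma 9.** Let $x\in X$, and let $w$ and $r\gtrapprox w$ be scales. Then
$$\operatorname{vol}\big(S(f(x),w)\cap B(x,r)\big)\gtrapprox rw^m, \tag{17}$$
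$$\operatorname{vol}\big(S(f(x),w)\cap B(x,C\Lambda^3w^q)\big)\gtrsim w^{q+d}. \tag{18}$$

*Proof.* The basic trajectory has $O(1)$ points per unit cube. So it leaves $B(x,r)$ within $O(r^d)\le K$ steps of unit length. Its $w$-neighborhood gives (17).

For (18), use a flood search with width $w'\in(w/4,w/2]$ and budget $\lambda=8(w')^q$. The lattice points nearest to the first $\lceil2\Lambda^3\lambda\rceil$ steps of the trajectory are accepted and connected to $x$. If the exploration were not cut off, the search would succeed by (15). Since $x$ is stuck, it is cut off, so it accepts $\gtrsim\lambda$ lattice points. Now apply (13). ∎

**Uniform subsets.** Let $M=\lceil\sqrt{\log N}\rceil$, and call the numbers $1,2^M,2^{2M},\dots$ *standard lengths*. Every scale is $\approx$ a standard length. Call a set *uniform up to $r_0$* if, for each standard $s\le r_0$, all occupied dyadic $s$-cubes contain the same number of its points, and this number is a power of two.

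For any scale $r_0$, every $Y\subset X$ has a subset of size $\approx|Y|$ that is uniform up to $r_0$. To construct it, keep one point per unit cube and work upward through the standard lengths. At each length, discard children so that every occupied cube has a power-of-two number of occupied children. Then keep only the cubes with the value of that number that retains the most points. Each of the $O(\sqrt{\log N})$ stages loses a factor $O(M)$, for a total loss of $N^{o(1)}$.

If $Y$ is an $r_0$-thread, then for standard $s\le r_0$ each occupied $s$-cube of this subset contains $\gtrapprox s$ points, and these points form an $s$-thread.

### 3.5 Two inequalities

Define
$$t_*=\frac dm,\qquad b=1+\frac{\max\{\alpha(q),d\}}q,\qquad\bar\alpha=\max\{\alpha,m\},$$
$$\psi(t)=\alpha(t)+\bar\alpha(t)-mt,\qquad\beta_\tau(t)=\bar\alpha(\tau)-m\tau+\frac tq\,\alpha\Big(\frac{q\tau}t\Big).$$

**Lemma 10.** We have
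$$\alpha(t)\ge bt\qquad(0<t\le t_*), \tag{A}$$
$$\alpha(t)\ge t+\min\Big\{\min_{[\tau,t]}\psi,\ \beta_\tau(t)\Big\}\qquad(1\le\tau<t). \tag{B}$$

*Proof.* Let $W$ be a scale, $r\approx W^t$, and $Y$ an $r$-thread. Choose a standard $r_0\approx r$ with $5\sqrt d\,r_0\le r$, and replace $Y$ by a subset uniform up to $r_0$. Each occupied $r_0$-cube contains $\mu$ points, where $W^t\lessapprox\mu\lesssim r_0^d$.

For such a cube $Q_0$, let $x$ be the highest point of $Y\cap Q_0$, and put
$$h=f(x),\qquad V=\operatorname{vol}\big(S(h,W)\cap5Q_0\big).$$
Choose the cube with the least $V$. The cubes $5Q_0$ have bounded overlap, so $\mathcal V(Y,W,r)/|Y|\gtrsim V/\mu$. It suffices to bound $V/\mu$ below.

Let $Z$ be a uniform subset, of size $\approx\mu$, of the $\mu/2$ lowest points of $Y\cap Q_0$. It is an $r_0$-thread. Every $x'\in Z$ has $x'\preceq x$ and $f(x')\le h-\mu/2$.

Fix a small $\eta>0$. We use tree searches from $x$ with
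$$\lambda\approx\mu W^{-\eta},\qquad w\approx W^{(t-2\eta)/q},\qquad W/4<W'\le W/2.$$
Condition (15) holds for every $x'\in Z$ and every $\varrho\lessapprox W^{t-2\eta}$. All parameters below are rounded to powers of two and are permitted for large $k$. Since $x$ is stuck and $\Lambda\to\infty$, Markov's inequality gives the following principle.

> $(*)$ Suppose the exploration, run without its cutoff, hits one of these sets $S(f(x'),w)\cap B(x',\varrho)$ with probability bounded away from zero. Then its expected number of queries is $\gtrsim\lambda$.

*Proof of (A).* Since $\alpha(t)/t$ is continuous and nonincreasing, we may assume $1<t<t_*$. There is a set $U=S(f(x'),w)\cap B(x',\varrho)$ with $x'\in Z$, $\varrho\approx w^q$ and
$$\operatorname{vol}U\gtrapprox w^{qb}.$$
If $\alpha(q)\le d$, this is (18). Otherwise apply (16) to the points of $Z$ in an occupied cube of standard side $\approx w^q$. Note that $U\subset3Q_0$.

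Take $J=1$, $n_1=\theta_1=1$, $\nu\asymp1/\operatorname{vol}U$, and $r_1\asymp W$ with $6\sqrt d\,r_1\le W'$. Since $t<q$, we have $w\le W'/2$. Every $r_1$-cube $Q$ meeting $U$ therefore has $3Q\subset S(h,W')$ and becomes live. So $U$ is hit with probability bounded away from zero.

By (14), the expected cost is $\lessapprox W^{d(t-1)}+V/\operatorname{vol}U$. Since $d(t-1)<t$, the first term is polynomially smaller than $\lambda$ when $\eta$ is small. So $(*)$ gives $V/\mu\gtrapprox W^{b(t-2\eta)-\eta}$. Let $\eta\to0$.

*Proof of (B).* Take $2\eta<t-\tau$. Choose fixed $t=t_0>t_1>\dots>t_J=\tau$ with gaps at most $\eta$, and standard $r_i\approx W^{t_i}$. Call an $r_i$-cube a *target* if it meets $Z$. Let $G_i$ be the number of targets of level $i$, so $G_0=1$. Let $V_i$ be the least value of $\operatorname{vol}(S(h,W')\cap3Q)$ over these targets. By (16) and (17),
$$G_iV_i\gtrapprox\mu W^{\alpha(t_i)},\qquad V_i\gtrapprox r_iW^{\bar\alpha(t_i)}. \tag{19}$$

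Take $\theta_i=G_{i-1}/G_i$ and $n_i\asymp(3r_i)^d/V_i$. A live target of level $i-1$ contains exactly $1/\theta_i$ targets of level $i$. Each becomes live independently with probability $\gtrsim\theta_i$. As $J$ is fixed, some target of level $J$ is live with probability bounded away from zero.

For a target $Q$ of level $J$, let $x'$ be the highest point of $Z\cap Q$. By (16),
$$\operatorname{vol}\big(S(f(x'),w)\cap3Q\big)\gtrapprox\frac\mu{G_J}\,w^{\alpha(q\tau/(t-2\eta))}.$$
Choose $\nu$ comparable to the reciprocal of the least of these volumes. Then $(*)$ applies, with $\varrho\asymp r_J$.

By (14), the expected number of live cubes of level $i$ is $O(V/(G_iV_i))$. This also holds for $i=0$. By (19) and $\alpha(t_{i-1})\ge\alpha(t_i)$, the expected cost of level $i$ is
$$\lesssim\frac V{G_{i-1}V_{i-1}}\Big(\frac{r_{i-1}}{r_i}\Big)^d\frac{r_i^d}{V_i}\lessapprox\frac V\mu\,W^{d\eta-\psi(t_i)}.$$
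The expected cost of the Poisson sampling is
$$\lesssim\frac V{G_JV_J}\,r_J^d\,\nu\lessapprox\frac V\mu\,W^{-\beta_\tau(t-2\eta)}.$$
By $(*)$, these costs sum to $\gtrsim\lambda\gtrapprox W^{t-\eta}$. Letting $\eta\to0$ proves (B). ∎

### 3.6 The inequalities are inconsistent

From (A) and $\alpha(t)\le mt$ we get $b\le m$. Hence $\alpha(q)\le q(m-1)$. Since also $m\le q(m-1)$,
$$\psi(q)\le q(m-2). \tag{20}$$
We will contradict (20) using the following consequence of (B).

**Lemma 11.** Let $1\le\tau\le t_*\le u$, and let $C>0$ satisfy $C\ge(m-2)u$. Suppose $\psi\ge C$ on $[\tau,t_*]$, and every $t\in[t_*,u]$ satisfies
$$\psi(t)\ge C\qquad\text{or}\qquad2\beta_\tau(t)\ge C+(m-2)t. \tag{21}$$
Then $\psi\ge C$ on $[\tau,u]$.

*Proof.* Otherwise $\psi(t')<C$ for some $t'<u$. Choose $C'<C$ greater than both $\psi(t')$ and $(m-2)t'$. Let $t\in(t_*,t')$ be the first point after $\tau$ where $\psi=C'$. By (B) and (21),
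$$C'\ge2\alpha(t)-mt\ge2\min\{C',\beta_\tau(t)\}-(m-2)t>C'.\qquad∎$$

**The case $d=3$.** Here $m=2$. By (A), $\psi\ge2(b-1)>0$ on $[1,t_*]$. Also $\beta_1\ge\alpha(1)/q>0$ on $[1,q]$. Lemma 11 with $\tau=1$, $u=q$ and a small $C>0$ gives $\psi(q)>0$. This contradicts (20).

**The two remaining cases.** Both satisfy $q(m-2)=m$, with these values:

| $q$ | $m$ | $t_*$ | lower bound $1+d/q$ on $b$ |
|---|---|---|---|
| 2 | 4 | $5/4$ | $7/2$ |
| 3 | 3 | $4/3$ | $7/3$ |

In both, $m-1<b\le m$ and $bt_*>m$. So $\psi(t)=2\alpha(t)-mt$ for $t\ge t_*$.

Put $C_0=2m-m^2/b$. Then $(m-2)t_*\le C_0\le b$. On $[1,t_*]$, (A) gives
$$\psi(t)\ge bt+\max\{bt,m\}-mt\ge C_0,$$
since the middle expression is minimized at $t=m/b$.

*Step 1: $\psi\ge C_0$ on $[1,C_0/(m-2)]$.* Let $C$ be the largest number in $[(m-2)t_*,C_0]$ such that $\psi\ge C$ on $[1,u]$, where $u=C/(m-2)$. Note that
$$\alpha(u)\ge(C+mu)/2=(m-1)u. \tag{22}$$

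Suppose $C<C_0$, so that $u<q$. We show that for $\tau=1$, every $t\in[t_*,u]$ satisfies one of the inequalities (21) strictly. By compactness, Lemma 11 then applies with slightly larger $C$ and $u$, contradicting maximality.

Put $\xi=q/t$, so that $\beta_1(t)\ge\alpha(\xi)/\xi$. There are three cases.

* If $\xi\le t_*$, then $2\beta_1(t)\ge2b>2C\ge C+(m-2)t$.

* If $t_*\le\xi\le u$, then $2\beta_1(t)\ge m+Ct/q$. This exceeds $C+(m-2)t$ by $(m-C)(1-t/q)>0$.

* If $\xi\ge u$, then (22) gives $2\beta_1(t)\ge2(m-1)ut/q$. Also $\psi(t)\ge2bt_*-mt$. If neither inequality in (21) held strictly, we would have
$$\frac1t+\frac1u\ge\frac{2(m-1)}m,\qquad(m-2)u+mt\ge2bt_*.$$
Recall that $t_*\le t\le u$. For $m=4$, the first inequality gives $t\le\frac43$ and $u\le\frac{10}7$, so $2u+4t\le\frac{172}{21}<\frac{35}4\le2bt_*$. For $m=3$, it gives $t\le\frac32$ and $u\le\frac{12}7$, so $u+3t\le\frac{87}{14}<\frac{56}9\le2bt_*$. Both contradict the second inequality.

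Hence $C=C_0$.

*Step 2: $b=m$.* Since $u\le q$, (22) gives
$$q(b-1)\ge\alpha(q)\ge\frac{(m-1)C_0}{m-2}.$$
Using $q(m-2)=m$, this rearranges to $(b-m)(b-m+1)\ge0$. As $m-1<b\le m$, we get $b=m$. Consequently $C_0=m$, $\psi\ge m$ on $[1,q]$, and $\alpha(t_*)=\psi(t_*)=d$.

*Step 3.* For $t\in[t_*,q]$ we have $qt_*/t\in[t_*,q]$. Therefore
$$2\beta_{t_*}(t)=\frac{2t}q\,\alpha\Big(\frac{qt_*}t\Big)\ge\frac tq\Big(m+\frac{mqt_*}t\Big)=(m-2)t+d.$$
Lemma 11 with $\tau=t_*$, $u=q$ and $C=d$ gives $\psi(q)\ge d>m=q(m-2)$. This contradicts (20).

This proves Proposition 8, and with it Theorem 2. ∎

**Remark.** For $p\ge2$, a terminating basic step is an interior minimizer of its model. In the original units it therefore also satisfies $\nabla^2f\succeq-C_p\,\mathcal L^{1/p}\epsilon^{(p-1)/p}I$. So the same threshold holds for approximate second-order stationary points with this curvature tolerance.

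## 4. An explicit bound: proof of Proposition 3

Use the normalization of Section 3.1, and put $F(z)=f(z)+\frac12\|z\|$. A nonterminating basic step lowers $F$ by at least $\frac12$, and $\{F\le F(0)\}\subset B(0,2T)$.

Cover this ball by $M=O((T/w)^d)$ closed grid cubes of side $w\in[1,T]$, and put $E=\lceil(\sqrt d\,w)^q\rceil$. One query at the center of a cube gives a number $v$ within $E$ of the minimum of $F$ on the cube. It also gives a point of the cube with $F\le v+E$.

1. Query $\lceil\sqrt M\rceil$ random cubes, and let $v^*$ be the least value obtained. Call a cube *low* if $v<v^*$. The expected number of low cubes is at most $\sqrt M$.

2. Start from whichever of the origin and the point belonging to $v^*$ has smaller $F$, and take $4E+1$ basic steps. Unless one terminates, we reach $z$ with $F(z)<v^*-E$ and $F(z)\le F(0)$. Every point with $F\le F(z)$ now lies in a low cube.

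3. Explore the connected component of low cubes containing $z$, where touching cubes are adjacent. Let $z'$ have the least $F$ among $z$ and the points obtained from these cubes. Then $F(z')$ is within $2E$ of the minimum of $F$ on the component.

4. Follow the basic trajectory from $z'$. Its steps have length $1$ and it stays in $\{F\le F(z)\}$, so it cannot leave the component. It therefore terminates within $4E+1$ steps.

The expected cost is $O((T/w)^{d/2}+w^q)$. Taking $w=T^{d/(d+2q)}$ and applying Markov's inequality gives $\mathsf Q_{p,d}(T)=O(T^{dq/(d+2q)})$. For $d=3$ and $q=2$ this is $O(T^{6/7})$. ∎
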